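# Global regularity for three-dimensional compressible gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an inviscid compressible liquid of infinite depth and constant sound speed, with a free surface, under gravity and without surface tension. We prove that small, smooth, compactly supported irrotational perturbations of hydrostatic equilibrium stay smooth for all time. They decay like $t^{-1}$, the divergence of the velocity decays faster, and the surface scatters to a linear deep-water wave with no long-wave component. For data with vorticity of size $\sigma$ we obtain the lifespan $\sigma^{-1+\delta}$ for every $\delta>0$.

## 1. Introduction

A liquid occupies $\{(x,z)\in\mathbb R^2\times\mathbb R: z<\eta(t,x)\}$ under gravity $g>0$, with pressure $p=c^2(\rho-\rho_*)$. This is the equation of state used by Longuet-Higgins [15], and the case $\gamma=1$ of the family in [16]. We take $2c^2/g$, $2c/g$ and $\rho_*$ as units of length, time and density. This reduces all values of $c,g>0$ to $c=1$, $g=2$. With $h=\log\rho$, $v=(v',v_3)$ and $D=\partial_t+v\cdot\nabla$, the equations are
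$$
\begin{aligned}
&Dv+\nabla h+2e_3=0,\qquad Dh+\operatorname{div}v=0 &&\text{for } z<\eta,\\
&h=0,\qquad \eta_t+v'\cdot\nabla_x\eta=v_3 &&\text{for } z=\eta .
\end{aligned}\tag{1.1}
$$
The hydrostatic equilibrium is $v=0$, $\eta=0$, $h=-2z$.

### Previous results

Lindblad [13] proved local existence for a bounded compressible liquid, and Trakhinin [23] treated unbounded domains. Lindblad and Luo [14] and Luo [16] proved a priori estimates and the incompressible limit. Further local well-posedness results are in [17, 18]. Luo [16] presents his weighted estimates as a first step toward long-time existence for compressible irrotational water waves.

To my knowledge, the Cauchy theory of (1.1) has remained local in time. The known global solutions of related compressible free-surface problems are two-dimensional steady waves [19], viscous flows [5] and expanding gases [7].

For incompressible irrotational water waves in three dimensions, global regularity is due to Wu [24] and to Germain, Masmoudi and Shatah [3]; see also [8]. Ginsberg and Pusateri [4] proved the lifespan $\sigma^{-1+\delta}$ for incompressible flows whose vorticity has size $\sigma$ and vanishes on the surface. Compressibility adds an obstruction: without gravity, arbitrarily small perturbations of a constant state can form shocks [21, 2, 11].

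### New results

We use the enthalpy as vertical coordinate. Write the level surface $\{h=-2y\}$ as
$$z=y+\zeta(t,x,y),\qquad (x,y)\in H:=\mathbb R^2\times(-\infty,0].$$
The unknown is $U=(v,\zeta)$, as a function of $(t,x,y)$. Thus $\eta=\zeta|_{y=0}$, and the equilibrium is $U=0$. Put $H_R=H\cap\{|(x,y)|\le R\}$. By a *solution* we mean a smooth solution whose support is bounded on bounded time intervals.

Data $U_0\in C_c^\infty(H)$ with $1+\partial_y\zeta_0>0$ are *admissible* if they satisfy the compatibility conditions $D^jh=0$ on the surface for all $j\ge1$. These conditions are necessary for smoothness. By Lemma 2.4, any sufficiently small $C_c^\infty$ surface elevation and surface potential come from small admissible irrotational data.

Let $\Lambda=\sqrt{2|\nabla_x|}$, which is $\sqrt{g|\nabla_x|}$ in the original units.

**Theorem 1.** *There is an integer $N_0$ such that for every $R\ge 1$ there are $\varepsilon_0,C>0$ with the following property. Let $U_0$ be admissible, irrotational and supported in $H_R$, with $\varepsilon:=\|U_0\|_{H^{N_0}}\le\varepsilon_0$. Then (1.1) has a unique solution for all $t\ge0$, and:*

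*(a) The solution satisfies*
$$\sum_{|\alpha|\le2}\sup_H e^{-3y/4}|\partial^\alpha U(t)|\le C\varepsilon\langle t\rangle^{-1},\qquad \|e^{-y}U(t)\|_{H^{N_0-1}}\le C\varepsilon\langle t\rangle^{C\varepsilon}.$$
*In particular, the Taylor sign condition holds uniformly in time.*

*(b) $\|\operatorname{div}v(t)\|_{L^\infty}\le C\varepsilon\langle t\rangle^{-6/5}$.*

*(c) There is $\eta_\infty\in L^2(\mathbb R^2;\mathbb C)$ with*
$$\|\eta(t)-\operatorname{Re}(e^{it\Lambda}\eta_\infty)\|_{L^2}\le C\varepsilon\langle t\rangle^{-1/5}.$$
*Its Fourier transform vanishes for $|k|<1$, that is, for $|k|<g/(2c^2)$ in the original units.*

**Theorem 2.** *For $\delta\in(0,1)$ and $R\ge1$ there are $N_\delta$ and $\varepsilon_\delta>0$ with the following property. Let $U_0$ be admissible and supported in $H_R$, with $\|U_0\|_{H^{N_\delta}}\le\varepsilon_\delta$. Put $\sigma=\|\operatorname{curl}v_0\|_{L^2}$. Then the solution exists for $0\le t\le\sigma^{-1+\delta}$.*

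In Theorem 2 the vorticity need not vanish on the surface. Both theorems use the constant sound speed and the infinite depth. They hold for every $c$, but I do not claim a smallness threshold that is uniform in the incompressible limit.

### The mechanism

Stratification gives sound waves a Klein–Gordon mass. This is Lamb's acoustic cutoff [12], and it plays the role that the electric field plays in Guo's theorem [6]. The surface mode has exactly the incompressible frequency $\Lambda$, but it has finite energy only for $|k|>1$; see [25, Theorem 2.1]. At $|k|=1$ it meets the acoustic continuum tangentially.

Surface waves decay only like $t^{-1}$, and the energy estimate needs this exact rate. We obtain it from three observations.

1. The nonlinearity gains an exponential factor in depth, so estimates localized near the surface suffice.
2. In such norms the propagator decays, except at frequencies near the surface mode. Three such frequencies never resonate. This gives a version of Shatah's normal form [20] that uses only Fourier supports.
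3. The field $S=t\partial_t+2x\cdot\nabla_x$ is not a symmetry of (1.1). Its commutator with the localized propagator is nevertheless bounded in time, because of the tangency at $|k|=1$.

The last point lets us use vector fields as in [10, 24].

## 2. Energy estimates and local theory

Let $\partial_0=\partial_t$, $\partial_3=\partial_y$ and $J=1+\zeta_y$. In the new coordinates the Eulerian derivatives are
$$\tilde\partial_a=\partial_a-J^{-1}(\partial_a\zeta)\partial_y,\qquad a=0,1,2,3.$$
Since $h=2\zeta-2z$, system (1.1) becomes
$$Dv+2\tilde\nabla\zeta=0,\qquad 2D\zeta+\tilde\nabla\cdot v-2v_3=0\ \text{ in }H,\qquad \zeta_t=v\cdot\nu\ \text{ on }\partial H,\tag{2.1}$$
where $\nu=(-\nabla_x\zeta,1)$ and
$$D=\partial_t+v'\cdot\nabla_x+W\partial_y,\qquad W=J^{-1}(v\cdot\nu-\zeta_t)=\tfrac12\tilde\nabla\cdot v.$$
Thus $W=0$ on $\partial H$, and
$$U_t=\mathcal F(U,\nabla U),\qquad \mathcal F\text{ smooth near }0,\quad \mathcal F(0)=0.\tag{2.2}$$
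The density is $\rho=e^{-2y}$. The mass measure $d\mathfrak m=\rho J\,dx\,dy$ satisfies $\frac d{dt}\int f\,d\mathfrak m=\int Df\,d\mathfrak m$.

Let $\Omega=x_1\partial_2-x_2\partial_1$. We use three families of vector fields:
$$Z\in\{\partial_1,\partial_2,\partial_y,\Omega\},\qquad T\in\{\partial_t,\partial_1,\partial_2,\Omega\},\qquad \Gamma\in\{\partial_t,\partial_1,\partial_2,\partial_y,\Omega\}.$$
The symbols $Z^\alpha,T^\alpha,\Gamma^\alpha$ denote words of length $|\alpha|$. Write $\|\cdot\|$ for the norm of $L^2(H,\rho\,dx\,dy)$, and set
$$X_N(t)=\sum_{|\alpha|\le N}\|Z^\alpha U\|,\qquad A(t)=\sum_{|\alpha|\le2}\|Z^\alpha U\|_{L^\infty}.$$
Sobolev's inequality gives $A\lesssim X_4$. In this section solutions satisfy $A\le a_0$, where $a_0$ is a small absolute constant, independent of $N$.

### Products

A *monomial* of degree $q\ge1$ is an expression $b(U,\nabla U)\prod_{i=1}^q\Gamma^{\alpha_i}U_{j_i}$ with $b$ smooth. Its *excess* is $\sum_i(|\alpha_i|-2)_+$.

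**Lemma 2.1.** *Let $N\ge2$. A monomial of degree $q$ and excess at most $N-2$ has norm $\|\cdot\|\lesssim_N A^{q-1}X_N$. Also $|\Gamma^\alpha U|\lesssim A$ for $|\alpha|\le2$.*

*Proof.* By (2.2) and induction, $\Gamma^\alpha U$ is a sum of monomials in spatial derivatives $Z^{\beta_i}U$ with $\sum(|\beta_i|-1)_+\le(|\alpha|-1)_+$. These have excess at most $(|\alpha|-2)_+$. This proves the last claim and reduces the first to spatial monomials.

For the measure $\rho\,dx\,dy$ and exponents in $[2,\infty]$ with $2/p=1/p_0+1/p_1$, we have
$$\|Zf\|_p^2\lesssim\|f\|_{p_0}\big(\|f\|_{p_1}+\|Z^2f\|_{p_1}\big).$$
For tangential $Z$, integrate by parts. For $Z=\partial_y$, apply the one-dimensional Gagliardo–Nirenberg inequality on unit intervals, and then Hölder's inequality. Iteration gives
$$\sum_{|\alpha|\le j}\|Z^\alpha f\|_{2n/j}\lesssim\|f\|_\infty^{1-j/n}\Big(\sum_{|\alpha|\le n}\|Z^\alpha f\|\Big)^{j/n}.$$
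Take $f=(Z^\beta U)_{|\beta|\le2}$ and $n$ equal to the excess, and use Hölder's inequality. If the excess is zero, put one factor in $L^2$ and the others in $L^\infty$. ∎

### The energy inequality

**Lemma 2.2.** *Suppose that*
$$DV+2\tilde\nabla Y=R_1,\qquad 2DY+\tilde\nabla\cdot V-2V_3=R_2\quad\text{in }H,$$
$$Y=\beta\xi,\qquad V\cdot\nu=(\partial_t+b\cdot\nabla_x)\xi+R_3\quad\text{on }\partial H.$$
*Assume $|\beta-1|+|b|+|\partial_{t,x}\beta|+|\nabla_xb|\lesssim A_*$, where $A\le A_*\le2a_0$. Let $\Phi\ge0$ satisfy $\Phi_t+2|\nabla\Phi|\le0$, and put*
$$E=\tfrac12\int_H\Phi(|V|^2+4Y^2)\,d\mathfrak m+\int_{\partial H}\Phi\beta\xi^2dx.$$
*Then*
$$E'\lesssim A_*E+E^{1/2}\big(\|\Phi^{1/2}(R_1,R_2)\|+\|\Phi^{1/2}R_3\|_{L^2(\partial H)}\big).$$

*Proof.* Since $\tilde\nabla\rho=-2\rho(e_3-\tilde\nabla\zeta)$,
$$\tfrac12\rho D(|V|^2+4Y^2)+2\tilde\nabla\cdot(\rho YV)=\rho\big(V\cdot R_1+2YR_2+4YV\cdot\tilde\nabla\zeta\big).$$
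Multiply by $\Phi J$ and integrate. The boundary flux is $2\int\Phi\beta\xi\,V\cdot\nu\,dx$. It gives the time derivative of the boundary energy, up to the stated errors and a term containing derivatives of $\Phi$. All terms containing derivatives of $\Phi$ contribute at most
$$\tfrac12\int_H(D\Phi+|\tilde\nabla\Phi|)(|V|^2+4Y^2)\,d\mathfrak m+\int_{\partial H}(\Phi_t+b\cdot\nabla_x\Phi)\beta\xi^2dx$$
to $E'$. This is nonpositive when $a_0$ is small. ∎

**Proposition 2.3.** *(i) For every $N\ge2$,*
$$X_N(t)\lesssim_N X_{N+1}(0)\exp\Big(C_N\int_0^tA\Big).$$
*Irrotationality is preserved.*

*(ii) If $U^\circ$ is a second solution and $\dot U=U-U^\circ$, then*
$$\|\dot U(t)\|\lesssim\big(\|\dot U(0)\|+\|\partial_y\dot U(0)\|\big)\exp\Big(C\int_0^t(A+A^\circ)\Big).$$

*(iii) Two solutions that agree initially on $H\cap B(X_0,d)$ agree on $H\cap B(X_0,d-2t)$. They need only be defined, and satisfy the pointwise bounds expressed by $A\le a_0$, in this cone.*

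*Proof of (i).* **Tangential derivatives.** In this step let $\Omega$ act on $v$ as the Lie derivative $\Omega v-e_3\times v$. This gives equivalent norms, and the fields $T$ then commute with the linear part of (2.1). For $|\alpha|\le N$ put $(\dot v,\dot\zeta)=T^\alpha U$, and introduce Alinhac's good unknowns [1]:
$$V=\dot v-(\tilde\partial_3v)\dot\zeta,\qquad Y=\dot\zeta-(\tilde\partial_3\zeta)\dot\zeta=\dot\zeta/J.$$
The first variation of $\tilde\partial_af$ in the direction $(\dot f,\dot\zeta)$ is
$$\tilde\partial_a\dot f-(\tilde\partial_3f)\tilde\partial_a\dot\zeta=\tilde\partial_a\big(\dot f-(\tilde\partial_3f)\dot\zeta\big)+\dot\zeta\,\tilde\partial_a\tilde\partial_3f.$$
Apply $T^\alpha$ to the interior equations. The result is the linearized equation, plus monomials of degree at least two and excess at most $N-2$. By Lemma 2.1, $(V,Y)$ satisfies the interior equations of Lemma 2.2 with $\|(R_1,R_2)\|\lesssim AX_N$.

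On the boundary, $\dot v\cdot\nu-(\partial_t+v'\cdot\nabla_x)\dot\zeta$ equals $-v'\cdot\nabla_x\zeta$ if $\alpha=0$. Otherwise it is a sum of terms
$$T^{\alpha_1}v'\cdot\nabla_xT^{\alpha_2}\zeta,\qquad |\alpha_1|,|\alpha_2|\ge1,\quad|\alpha_1|+|\alpha_2|\le N.$$
The term for $\alpha=0$ and the terms with $|\alpha_1|=1$ are bounded by $CA\sum_{|\gamma|\le N}|T^\gamma\zeta|$. The remaining terms have excess at most $N-3$, so their $y$-derivatives have excess at most $N-2$. By the trace inequality they are $O(AX_N)$ in $L^2(\partial H)$.

Lemma 2.2 therefore applies with $\xi=\dot\zeta$, $\beta=1/J$, $b=v'$ and $\Phi=1$. Call the resulting energy $E^\alpha$.

**Vorticity.** The vorticity $\omega=\tilde\nabla\times v$ satisfies $D\omega=\omega\cdot\tilde\nabla v-\omega\,\tilde\nabla\cdot v$. In particular it stays zero if it vanishes initially. For $|\alpha|\le N-1$, the function $D\Gamma^\alpha\omega$ is a sum of monomials of degree at least two and excess at most $N-2$. Hence
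$$E_N=\sum_{|\alpha|\le N}E^\alpha+\sum_{|\alpha|\le N-1}\int|\Gamma^\alpha\omega|^2d\mathfrak m$$
satisfies $E_N'\lesssim A(E_N+X_N^2)$. The trace inequality gives $E_N\lesssim X_{N+1}^2$.

**Normal derivatives.** We have
$$\tilde\partial_3\zeta=-\tfrac12Dv_3,\qquad \tilde\partial_3v_3=2v_3-2D\zeta-\tilde\partial_1v_1-\tilde\partial_2v_2,$$
$$\tilde\partial_3v_1=\tilde\partial_1v_3+\omega_2,\qquad\tilde\partial_3v_2=\tilde\partial_2v_3-\omega_1.$$
By the implicit function theorem, $\partial_yU=\mathcal G(v,\partial_{t,x}U,\omega)$, with $\mathcal G$ smooth and $\mathcal G(0)=0$. For $|\alpha|=n-1$ this gives
$$\|\Gamma^\alpha\partial_yU\|\lesssim\|\Gamma^\alpha\partial_{t,x}U\|+\|\Gamma^\alpha\omega\|+X_{n-1}.$$
Indeed, the other terms in the chain rule are absent for $n\le2$, and have excess at most $n-3$ otherwise. Induction on $n$, and for fixed $n$ on the number of $y$-derivatives, gives $X_N^2\lesssim E_N$. Gronwall's inequality proves (i).

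*Proof of (ii) and (iii).* With $\dot f=f-f^\circ$, we have the exact identity
$$\tilde\partial_af-\tilde\partial_a^\circ f^\circ=\tilde\partial_a\dot f-(\tilde\partial_3^\circ f^\circ)\tilde\partial_a\dot\zeta.$$
On the boundary, $(\partial_t+v^{\circ\prime}\cdot\nabla_x)\dot\zeta=\dot v\cdot\nu$. So Lemma 2.2 applies to $V=\dot v-(\tilde\partial_3^\circ v^\circ)\dot\zeta$ and $Y=\dot\zeta/J^\circ$, with $A_*=A+A^\circ$ and
$$|R_1|+|R_2|\lesssim A_*|\dot U|,\qquad|R_3|\lesssim A_*|\dot\zeta|.$$
Take $\Phi=1$ for (ii), and $\Phi=(d-2t-|(x,y)-X_0|)_+^2$ for (iii). ∎

### Compatible data and local existence

In the next lemma, derivatives of $(v,h)$ are Eulerian.

**Lemma 2.4.** *Let $(v,h)$ be smooth on the closure of a smooth domain $\mathcal O$, with $h>0$ inside and $h=0$, $\nabla h\ne0$ on $\partial\mathcal O$. Suppose that the defects $d_j=D^jh|_{\partial\mathcal O}$, computed formally from (1.1), are all supported in a compact set $K$.*

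*(i) One can make all defects vanish by adding an $O(h^2)$ function to $h$ and the gradient of an $O(h^2)$ function to $v$. The corrections can be supported arbitrarily near $K$, and $h$ stays positive inside.*

*(ii) For each $n$ there is $n'$ with the following property. Suppose the data are given by a function $U$ supported in $H_R$ and small in $C^{2n'}$. Then, for any $\gamma>0$, the corrected data $U^\circ$ can be chosen supported in $H_{R+2}$, with*
$$\|U^\circ-U\|_{C^n}\lesssim\gamma+\sum_{j\le n'}\|d_j\|_{C^{n'}}.$$

*Proof.* By induction, $D^jh$ equals $\Delta^{j/2}h$ for even $j$ and $-\Delta^{(j-1)/2}\operatorname{div}v$ for odd $j$, up to a polynomial in derivatives of $(v,h)$ of order less than $j$.

Let $\chi\in C_c^\infty(-1,1)$ equal one near zero. At stage $j=1,2,\dots$, add
$$a_jh^j\chi(h/l_j)\ \text{ to }h\quad(j\text{ even}),\qquad \nabla\big(a_jh^{j+1}\chi(h/l_j)\big)\ \text{ to }v\quad(j\text{ odd}).$$
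In these expressions $h$ is the original function, and $a_j$ is a boundary function extended along a collar. This step leaves the earlier defects unchanged, and changes the $j$-th by a nonvanishing multiple of $a_j$. Choose $a_j$ to cancel the $j$-th defect.

The functions $a_j$ are supported in $K$ and do not depend on the widths $l_i$. The $j$-th correction is $O(l_j)$ in $C^{j-1}$. If the widths decrease fast enough, the series converges in $C^\infty$ and changes $h$ by at most $h/2$. This proves (i).

For (ii), take $a_j=a_j(x)$, and $l_j=1$ for $j\le n+1$. Inductively, each of these $a_j$ and its derivatives are bounded linearly by finitely many derivatives of $d_1,\dots,d_j$. The remaining corrections can be made arbitrarily small in $C^{n+1}$. Changing back to the coordinates $(x,y)$ gives the bound. ∎

We use Lindblad's local existence theorem [13, Theorem 1.1]. *Suppose gravity is absent and the initial domain is smooth and diffeomorphic to a ball. If the data are smooth and compatible to all orders, and the outward normal derivative of the pressure is negative on the boundary, then there is a solution for a short time, smooth up to the boundary.* Passing to a freely falling frame shows that the theorem also holds with constant gravity.

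**Proposition 2.5.** *Admissible data supported in $H_R$ with $A(0)\le a_0/2$ have a unique local solution. It is supported in $H_{R+2t}$ and continues as long as $A\le a_0/2$.*

*Proof.* Choose a smooth bounded convex body in $H$ that contains $H_{R+5}$. Let $\mathcal O$ be its image under $(x,y)\mapsto(x,y+\zeta_0)$. Keep $v_0$, and choose a defining function $h$ of $\mathcal O$ that equals $-2y$ on $H_{R+4}$. By Lemma 2.4(i), we can make these data compatible without changing them on $H_{R+3}$. Lindblad's theorem gives a solution.

For a short time, the coordinates $(x,y)$ represent this solution on $H_{R+2}$, with $A\le a_0$ there. By Proposition 2.3(iii), it vanishes near $\{|(x,y)|=R+1\}$. Restrict it to $H_{R+1}$ and extend it by zero. Uniqueness and the support property follow from Proposition 2.3.

If $A\le a_0/2$ on a bounded interval $[0,t_*)$, then every $X_N$ is bounded there. So $U$ has a smooth admissible limit at $t_*$, and we can restart. The junction is smooth by (2.2). ∎

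## 3. The linear problem

The velocity potential will satisfy
$$u_{tt}+2u_y-\Delta u=f_1\ \text{ in }H,\qquad u_{tt}+2u_y=f_2\ \text{ on }\partial H,\tag{3.1}$$
with $u=0$ for $t\le0$. We regard both components of $f=(f_1,f_2)$ as functions on $H$. We measure solutions and sources in the norms
$$|u|_p=\sup_{y}e^{-3y/4}\|u(\cdot,y)\|_{L^p(\mathbb R^2)},\qquad |f|_p^*=\sup_{y}e^{-3y/2}\|f(\cdot,y)\|_{L^p(\mathbb R^2)}.$$
Note that $|ab|_p^*\le|a|_p|b|_\infty$ and $|f|_p\le|f|^*_p$. From now on $\theta=1/100$.

### The Green function

Take the Fourier transform in $x$ and the Laplace transform in $t$, with dual variables $k$ and $\lambda$, $\operatorname{Re}\lambda>0$. Put
$$r=|k|,\qquad\Lambda=\sqrt{2r},\qquad\mu=\sqrt{\lambda^2+r^2+1},\quad\operatorname{Re}\mu>0.$$
Then $\psi=e^{-y}\hat u$ satisfies
$$-\psi''+\mu^2\psi=e^{-y}\hat f_1,\qquad(\lambda^2+2)\psi(0)+2\psi'(0)=\hat f_2(0).$$
We have the factorizations
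$$\lambda^2+2+2\mu=(\mu+1-r)(\mu+1+r),\qquad\lambda^2+\Lambda^2=(\mu+1-r)(\mu+r-1).$$
For a symbol $s=s(\lambda,r;y,y')$, define $\operatorname{Op}(s)$ by
$$\widehat{\operatorname{Op}(s)f}(y)=\int_{-\infty}^0e^{y-y'}s(y,y')\hat f_1(y')\,dy'+\tfrac12e^ys(y,0)\hat f_2(0).$$
Solving the ordinary differential equation gives $u=\operatorname{Op}(G)f$, where
$$G=G_0+\frac{2e^{\mu(y+y')}}{(\mu+1-r)(\mu+1+r)},\qquad G_0=\frac12\int_{|y-y'|}^{|y+y'|}e^{-\mu z}dz.$$
This computation is valid for smooth compactly supported $u$. If $u$ is given only for $t\le t_*$, extend it to such a function. Since $\operatorname{Op}(G)$ is causal, the formula holds for $t\le t_*$ and does not depend on the extension.

Multiplication by $\lambda^2+\Lambda^2$ removes the pole:
$$B:=(\lambda^2+\Lambda^2)G=\big(\mu^2-(r-1)^2\big)G_0+2\,\frac{\mu+r-1}{\mu+r+1}\,e^{\mu(y+y')}.\tag{3.2}$$

The fields $T$ commute with $\operatorname{Op}(G)$. The field $S=t\partial_t+2x\cdot\nabla_x$ transforms into $-\mathcal D-5$, where $\mathcal D=\lambda\partial_\lambda+2r\partial_r$. Hence
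$$T^\alpha S^ju=\operatorname{Op}(G)T^\alpha S^jf-j\operatorname{Op}(\mathcal DG)T^\alpha f,\qquad j=0,1.\tag{3.3}$$
We shall use
$$\mathcal D(\lambda^2+\Lambda^2)=2(\lambda^2+\Lambda^2),\qquad\mathcal D\mu=\mu+\frac{r^2-1}{\mu}.\tag{3.4}$$

Applying one $y$-derivative to (3.3) replaces $G$ by $(1+\partial_y)G$. Everything proved below for $G$ holds for $(1+\partial_y)G$, with the same proof. The resulting bounds for $y<0$ extend to $y=0$ by continuity.

### Kernel bounds

Call $s(\tau,\mu,r;y,y')$ *regular* if:

- it is smooth in $(\tau,r)\in\mathbb R\times[0,\infty)$ and holomorphic in $\mu$ near $\{\operatorname{Re}\mu\ge0\}$;
- it and each of its derivatives in $(\tau,\mu,r)$ are polynomially bounded in all variables when $\operatorname{Re}\mu\ge0$.

We evaluate such symbols at $\lambda=i\tau+0$.

Fix a smooth $\chi_0(r)$ that equals $0$ for $r\le\frac12$ and $1$ for $r\ge\frac34$. Then $B$ and $(1-\chi_0)G$ are regular.

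Only finitely many symbols will occur. Fix an integer $M\ge2$ that is large enough for all of them, and set $\mathcal M=(1+\partial_t)^M(1-\Delta_x)^M$. Let $\kappa_s(t,r;y,y')$ be the inverse time transform of $(1+\lambda)^{-M}\langle r\rangle^{-2M}s$. Then
$$\operatorname{Op}(s)=\mathcal K_s\mathcal M,$$
where $\mathcal K_s$ is time convolution with $\kappa_s(t,|\nabla_x|)$, followed by the same operation in $y'$ as in $\operatorname{Op}$. Write $\Pi=\langle r\rangle^{-3}(\langle y\rangle\langle y'\rangle)^C$.

The next lemma derives local decay from the behavior at the threshold, in the spirit of [9].

**Lemma 3.1.** *If $s$ is regular, then for all $t\in\mathbb R$,*
$$|\kappa_{s/\mu}|+|\partial_r\kappa_s|\lesssim\langle t\rangle^{-1/2}\Pi,\qquad|\kappa_s|\lesssim\langle t\rangle^{-3/2}\Pi.$$
*Consequently:*

*(a) If $|f(t)|_2^*\le\langle t\rangle^{-1+2\theta}$, then $|\mathcal K_{s/\mu}f|_2+|\mathcal K_sf|_2\lesssim\langle t\rangle^{-1/2+2\theta}$.*

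*(b) If in addition $|f(t)|^*_\infty\le\langle t\rangle^{-2+2\theta}$, then $|\mathcal K_sf|_\infty\lesssim\langle t\rangle^{-5/4+2\theta}$.*

*(c) If $|f(t)|_2^*\le\langle t\rangle^{-1}$, then $|\mathcal K_sf|_2\lesssim\langle t\rangle^{-1}$.*

*Proof.* Let $d=\big||\tau|-\langle r\rangle\big|$, so that $|\mu|\ge d^{1/2}$. For large $M$, the function $\Psi=(1+i\tau)^{-M}\langle r\rangle^{-2M}s/\mu$ satisfies
$$|\Psi|\lesssim d^{-1/2}\langle\tau\rangle^{-2}\Pi,\qquad|\partial_\tau\Psi|\lesssim d^{-3/2}\langle\tau\rangle^{-2}\Pi.$$
For $|t|\le1$, integrate the first bound. For $|t|>1$, estimate $\int e^{it\tau}\Psi\,d\tau$ directly where $d<1/|t|$, and integrate by parts elsewhere. This bounds $\kappa_{s/\mu}$.

The function $\mu$ is absolutely continuous in each of $\tau$ and $r$, with $\partial_\tau\mu=-\tau/\mu$ and $\partial_r\mu=r/\mu$. So $t\kappa_s$ and $\partial_r\kappa_s$ both have the form $\kappa_{s'/\mu}$ with $s'$ regular. This gives the other two kernel bounds.

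In passing from $|\cdot|^*$ to $|\cdot|$, the weights combine to $e^{y/4+y'/2}$. This factor absorbs the polynomials in $y,y'$ and is integrable in $y'$. So (a) and (c) follow from Plancherel's theorem and convolution in time.

For (b), let $K(t,x)$ be the spatial kernel of $\kappa_s$. Up to polynomials in $y,y'$,
$$\|K\|_{L^{8/5}}\lesssim\|K\|_{L^2}^{3/4}\||x|K\|_{L^2}^{1/4}\lesssim\langle t\rangle^{-5/4}.$$
Interpolation gives $|f|^*_{8/3}\le\langle t\rangle^{-5/4+2\theta}$. Now use Hölder's inequality in $x$ and convolve in time. ∎

**Lemma 3.2.** *The kernels $\kappa_G$ and $\kappa_{\mathcal DG}$ vanish for $t<0$, and*
$$|\kappa_G|+|\kappa_{\mathcal DG}|\lesssim\Pi.$$
*For $t\ge0$,*
$$\kappa_G=c_+e^{it\Lambda}+c_-e^{-it\Lambda}+O(\langle t\rangle^{-1/2}\Pi),\tag{3.5}$$
*where $|c_\pm(r;y,y')|\lesssim\Pi$ and $c_\pm=0$ for $r\le1$.*

*Proof.* Both symbols are holomorphic in $\operatorname{Re}\lambda>0$ and polynomially bounded for $\operatorname{Re}\lambda\ge1$. This gives causality. Lemma 3.1 covers $(1-\chi_0)G$, and by (3.4) it also covers $(1-\chi_0)\mathcal DG$.

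For $r\ge\frac12$,
$$\kappa_G(t)=\int_0^t\frac{\sin\Lambda(t-t')}{\Lambda}\,\kappa_B(t')\,dt'.$$
Since $|\kappa_B|\lesssim\langle t\rangle^{-3/2}\Pi$, this gives the bound on $\kappa_G$ and the expansion (3.5). The coefficient $c_\pm$ is a multiple of $B$ at $\lambda=\pm i\Lambda$. There $\mu=|r-1|$, so (3.2) vanishes if $r\le1$.

Next, $\mathcal DG=(\mathcal DB-2B)/(\lambda^2+\Lambda^2)$. Apply (3.4), and Taylor's formula to $\partial_\mu B$ at $\mu=0$. We get
$$\mathcal DB-2B=s+\frac{r^2-1}{\mu}\,(\partial_\mu B)|_{\mu=0},$$
with $s=s(\mu,r;y,y')$ regular. The contribution of $s$ is bounded in the same way as that of $B$.

The inverse Laplace transform of $1/\mu$ is the Bessel function $J_0(\langle r\rangle t)$. From $J_0(t)=\sqrt{2/(\pi t)}\cos(t-\pi/4)+O(t^{-3/2})$ we obtain
$$\sup_{t>0}\Big|\int_0^tJ_0(t')e^{\pm iqt'}dt'\Big|\lesssim(1-q)^{-1/2},\qquad0\le q<1.$$
Take $q=\Lambda/\langle r\rangle$, so that $1-q^2=(r-1)^2/\langle r\rangle^2$. Then
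$$\Big|\int_0^t\sin\Lambda(t-t')\,J_0(\langle r\rangle t')\,dt'\Big|\lesssim\frac1{|r-1|}.$$
The factor $r^2-1$ cancels this singularity. Finally, $(1+\lambda)^{-M}$ has an integrable time kernel, and $\langle r\rangle^{-2M}$ absorbs the powers of $r$. ∎

### Frequencies near the surface mode

Fix $\chi_1\in C_c^\infty(-\frac1{10},\frac1{10})$ that equals one near zero. Let $P$ be the space-time Fourier multiplier with symbol
$$m(\tau,k)=\chi_0(r)\,\chi_1(|\tau|-\Lambda).$$

**Lemma 3.3.** *(i) $P=P_0\mathcal M$, where the convolution kernel of $P_0$ is $O_n(\langle(t,x)\rangle^{-n})$ for every $n$.*

*(ii) The symbols $(1-m)G$ and $\mu(1-m)\mathcal DG$ are regular. For $s=G$ and $s=\mathcal DG$ we have $(1-P)\mathcal K_s=\mathcal K_s(1-P)=\mathcal K_{(1-m)s}$.*

*(iii) $P(Pa\cdot Pb)=0$ for all Schwartz functions $a,b$ of $(t,x)$.*

*Proof.* All derivatives of $(1+i\tau)^{-M}\langle r\rangle^{-2M}m$ are integrable, which gives (i).

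For (ii), write
$$(1-m)G=(1-\chi_0)G+\chi_0\,\frac{1-\chi_1(|\tau|-\Lambda)}{\Lambda^2-\tau^2}\,B.$$
The same formula holds for $\mathcal DG$, with $\mathcal DB-2B$ in place of $B$. The poles have been cut out, and $|\mu|\ge d^{1/2}$ holds for all $\operatorname{Re}\lambda\geq0$. So dominated convergence as $\operatorname{Re}\lambda\downarrow0$ gives the operator identities.

For (iii), it suffices to show that no three points $(\tau_i,k_i)$ of $\operatorname{supp}m$ sum to zero. Suppose they do. After relabeling, $|\tau_3|=|\tau_1|+|\tau_2|$, and hence $\Lambda_1+\Lambda_2-\Lambda_3\le\frac3{10}$. On the other hand, $\Lambda_1,\Lambda_2\ge1$ and $\Lambda_3^2\le\Lambda_1^2+\Lambda_2^2$. These imply $\Lambda_1+\Lambda_2-\Lambda_3\ge2-\sqrt2$, a contradiction. ∎

### A Klainerman–Sobolev inequality

Inequalities of the following type are familiar for incompressible water waves; compare [24].

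**Lemma 3.4.** *There is an integer $\ell$ such that, for every smooth $a(t,x)$ compactly supported in $x$ and every $t\ge1$,*
$$t\,\|\chi_0(|\nabla_x|)a\|_{L^\infty}\lesssim\sum_{|\alpha|\le\ell}\Big(\|T^\alpha a\|_{L^2}+\|T^\alpha Sa\|_{L^2}+t\,\|T^\alpha(\partial_t^2+\Lambda^2)a\|_{L^2}\Big).$$
*All norms are taken at time $t$.*

*Proof.* Here hats denote the Fourier transform in $x$. Put $a_\pm=(\partial_t\pm i\Lambda)a$ and $f_\pm=e^{\mp it\Lambda}\hat a_\pm$, so that $\hat a=(\hat a_+-\hat a_-)/(2i\Lambda)$. Since $t\partial_t-2r\partial_r$ annihilates $t\Lambda$,
$$2r\partial_rf_\pm=e^{\mp it\Lambda}\Big[t(\partial_t^2+\Lambda^2)a-(\partial_t\pm i\Lambda)(S+3)a\Big]^\wedge.$$
Let $\gamma=r\chi_0f_\pm/\Lambda$, written in polar coordinates. The angular derivative corresponds to $\Omega$. So, for any fixed $n$ and large enough $\ell$, the right side of the lemma bounds
$$\int_{1/2}^\infty r\,\|\partial_r\gamma(r,\cdot)\|_{C^n(S^1)}\,dr.$$
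This follows from Cauchy–Schwarz, Sobolev's inequality on $S^1$ and Plancherel's theorem.

Write $\gamma(r,\cdot)=-\int_r^\infty\partial_r\gamma(r_1,\cdot)\,dr_1$. It remains to prove, for some absolute $n$, that
$$\Big|\int_{1/2}^{r_1}\int_{S^1}e^{i(\pm t\Lambda+rx\cdot\vartheta)}b(\vartheta)\,d\vartheta\,dr\Big|\lesssim\frac{r_1}{t}\,\|b\|_{C^n}.$$

Normalize $\|b\|_{C^n}=1$. By stationary phase on the circle [22, Ch. VIII], $\int e^{irx\cdot\vartheta}b\,d\vartheta$ is a sum of two terms $e^{\pm ir|x|}b_\pm(r|x|)$, where
$$|b_\pm(z)|+\langle z\rangle|b_\pm'(z)|\lesssim\langle z\rangle^{-1/2}.$$
On $r\ge\frac12$, these amplitudes have supremum and total variation $O(\langle x\rangle^{-1/2})$.

Up to sign, the radial phases are $t\Lambda(r)\pm r|x|$. If $|x|\le t\Lambda'(r_1)/2$, their derivatives are monotone and $\gtrsim tr_1^{-1/2}$. Van der Corput's lemma then gives the bound $r_1^{1/2}/t$. Otherwise $|x|\gtrsim tr_1^{-1/2}$. The second derivatives have size $\gtrsim tr_1^{-3/2}$, so van der Corput's lemma gives $(tr_1^{-3/2})^{-1/2}\langle x\rangle^{-1/2}\lesssim r_1/t$. ∎

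We increase $\ell$ so that $\ell\ge\max(10,3M)$. Then $\mathcal M$ has order at most $\ell$.

## 4. Proof of Theorem 1

Set $N=2400\ell+3$ and $N_0=N+1$. Constants may now depend on $R$. By Section 2, for small $\varepsilon$ the solution exists on $[0,4]$ and satisfies $X_N\lesssim\varepsilon$ there.

### Step 1. The equation for the potential

Define $\phi=\int_{-\infty}^yJv_3\,dy'$. It is supported in $H_{R+2t}$, and direct differentiation gives
$$\tilde\partial_3\phi=v_3,\qquad\tilde\partial_i\phi-v_i=\int_{-\infty}^yJ(\tilde\partial_iv_3-\tilde\partial_3v_i)\,dy'\quad(i=1,2).\tag{4.1}$$
Since the flow is irrotational, $v=\tilde\nabla\phi$. The momentum equation then gives Bernoulli's law $\tilde\partial_0\phi+\frac12|v|^2+2\zeta=0$. Equivalently,
$$\nabla\phi=v+v_3\nabla\zeta,\qquad\phi_t=-2\zeta+v_3\zeta_t-\tfrac12|v|^2.\tag{4.2}$$

By (2.1) and (4.2), $\phi$ satisfies the equations (3.1). The sources are smooth functions of $\partial^{\le2}U$ that vanish to second order.

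In their quadratic parts, use (4.2) to replace $U$ by $(\nabla\phi,-\phi_t/2)$. Then use the interior equation to eliminate $\phi_{yy}$ and its derivatives. Both substitutions produce only cubic errors.

Let $u$ be $\phi$ multiplied by a smooth function of $t$ that vanishes near $(-\infty,0]$ and equals one for $t\ge1$. Then $u$ solves (3.1) with source
$$F=Q+F_c+F_0,$$
where:

- $Q$ is a quadratic form with constant coefficients in the functions $\partial_{t,x}^\beta\partial_y^iu$, with $i\le1$ and $|\beta|+i\le3$;
- $F_c$ is the time cutoff multiplied by a smooth function of $\partial^{\le3}U$ that vanishes to third order;
- $F_0$ is supported in $0\le t\le1$ and is $O(\varepsilon)$ in every norm used below.

No other structure of the nonlinearity is needed.

### Step 2. The bootstrap assumption

Put $w=(u,U)$. Let $\varepsilon\le\varepsilon_1\ll1$ and $t_*\ge4$. Assume that on $[0,t_*]$,
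$$\langle t\rangle\sum_{|\alpha|\le3\ell}|\Gamma^\alpha w|_\infty+|Sw|_2\le\varepsilon_1.\tag{4.3}$$
We shall bound the left side by $C\varepsilon_2$, where $\varepsilon_2=\varepsilon+\varepsilon_1^2$ and $C$ is independent of $t_*$ and $\varepsilon_1$. Each commutator $[S,\Gamma]$ is a constant multiple of $\Gamma$, so the position of $S$ in a word does not matter.

Since $A\le\varepsilon_1\langle t\rangle^{-1}$, Proposition 2.3 gives
$$X_N(t)\lesssim\varepsilon\langle t\rangle^{C\varepsilon_1}\lesssim\varepsilon\langle t\rangle^\theta.\tag{4.4}$$
Integration by parts gives the Hardy inequality $\|f\|\le\|\partial_yf\|$. Hence $\|\Gamma^\alpha\phi\|\le\|\Gamma^\alpha(Jv_3)\|\lesssim X_N$ for $|\alpha|\le N-1$. Apply Sobolev's inequality, and use $|x|\le R+2t$ on the support. For $|\alpha|\le N-3$ this yields
$$|\Gamma^\alpha w|_2+|\Gamma^\alpha w|_\infty+\langle t\rangle^{-1}|\Gamma^\alpha Sw|_2\lesssim\varepsilon\langle t\rangle^\theta.\tag{4.5}$$

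We interpolate between (4.3) and (4.5). Let $[f]=\sup_{t\in I}|f(t)|_p$, where $I\subset[0,t_*]$ is a unit interval. Taylor's formula along the flow of $\Gamma$ gives $[\Gamma f]\lesssim l^{-1}[f]+l[\Gamma^2f]$ for $0<l\le\frac12$. For $\partial_y$ we flow downward, and for $\partial_t$ toward the farther end of $I$.

It follows that $M_j=\sum_{|\alpha|\le j}[\Gamma^\alpha f]$ satisfies $M_j^2\lesssim M_{j-1}M_{j+1}$, and so $M_j\lesssim M_0^{1-j/n}M_n^{j/n}$. Take $n=N-3$. We obtain
$$|\Gamma^\alpha w|_\infty\lesssim\varepsilon_1\langle t\rangle^{-1+\theta},\qquad|\Gamma^\alpha S^jw|_2\lesssim\varepsilon_1\langle t\rangle^\theta\qquad(|\alpha|\le12\ell,\ j\le1).\tag{4.6}$$
By the product rule,
$$|\Gamma^\alpha F|_\infty^*\lesssim\varepsilon_2\langle t\rangle^{-2+2\theta},\qquad|\Gamma^\alpha S^jF|_2^*\lesssim\varepsilon_2\langle t\rangle^{-1+2\theta}\qquad(|\alpha|\le11\ell,\ j\le1).\tag{4.7}$$

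### Step 3. The solution is close to a surface wave

Let $\chi_*(t)$ be a translate of a fixed smooth cutoff, equal to one for $t\le t_*-1$ and to zero for $t\ge t_*$. Consider
$$a=T^\alpha\partial_y^iS^ju,\qquad|\alpha|\le8\ell,\quad i,j\le1,$$
and set $a^\sharp=P(\chi_*a)$. This is a Schwartz function of $(t,x)$ for each $y$. By Lemma 3.3(i) and (4.6), for all $t\in\mathbb R$,
$$|a^\sharp|_2\lesssim\varepsilon_1\langle t\rangle^\theta,\qquad\text{and if }j=0,\quad|a^\sharp|_\infty\lesssim\varepsilon_1\langle t\rangle^{-1+\theta}.\tag{4.8}$$
We claim that for $t\le t_*-\sqrt{t_*}$,
$$|a-a^\sharp|_2\lesssim\varepsilon_1\langle t\rangle^{-1/2+2\theta},\qquad\text{and if }j=0,\quad|a-a^\sharp|_\infty\lesssim\varepsilon_1\langle t\rangle^{-5/4+2\theta}.\tag{4.9}$$

Represent $a$ by (3.3), differentiated in $y$ if $i=1$. Define $\tilde a$ for all $t$ by the same formula, with the sources $T^\alpha S^jF$ and $T^\alpha F$ multiplied by $\chi_*$. By causality, $\tilde a=a$ for $t\le t_*-1$. For such $t$,
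$$a-a^\sharp=(1-P)\tilde a+P_0\mathcal M(\tilde a-\chi_*a).$$
The first term satisfies (4.9), by Lemma 3.3(ii), Lemma 3.1(a),(b) and (4.7).

For the second term, $\mathcal M(\tilde a-\chi_*a)$ is supported in $t\ge t_*-1$. By Lemma 3.2, (4.6) and (4.7), it is $O(\varepsilon_1t_*)$ in $|\cdot|_2$, and also in $|\cdot|_\infty$ when $j=0$. Here we use that a multiplier of size $O(\langle r\rangle^{-3})$ maps $L^2$ to $L^2\cap L^\infty$. So for $t\le t_*-\sqrt{t_*}$, the second term is
$$O\big(\varepsilon_1t_*\langle t_*-t\rangle^{-20}\big)=O(\varepsilon_1\langle t\rangle^{-2}).$$
This proves (4.9).

### Step 4. Uniform bounds with the scaling field

Let $|\alpha|\le6\ell$ and $j\le1$. We claim that on $(-\infty,t_*]$,
$$\mathcal MT^\alpha S^jF=\mathcal N+\mathcal I,$$
where $\mathcal N$ is defined for all $t$, is Schwartz in $(t,x)$, and
$$P\mathcal N=0,\qquad|\mathcal N(t)|_2^*\lesssim\varepsilon_1^2\langle t\rangle^{-1+2\theta},\qquad\int_t^{t_*}|\mathcal I|_2^*\,dt'\lesssim\varepsilon_2\langle\max(t,0)\rangle^{-1/5}.\tag{4.10}$$

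Put the contributions of $F_0$ and $F_c$ into $\mathcal I$. The latter is $O(\varepsilon_1^3\langle t\rangle^{-2+3\theta})$ by (4.6).

The contribution of $Q$ is a sum of products $ab$ of functions as in Step 3, where $b$ contains no $S$. Put $a^\sharp b^\sharp$ into $\mathcal N$. Lemma 3.3(iii) and (4.8) give the first two assertions of (4.10). For $t\le t_*-\sqrt{t_*}$, the remainder satisfies
$$|ab-a^\sharp b^\sharp|_2^*\le|a-a^\sharp|_2\,|b|_\infty+|a^\sharp|_2\,|b-b^\sharp|_\infty\lesssim\varepsilon_1^2\langle t\rangle^{-5/4+3\theta}.$$
On the final interval of length $\sqrt{t_*}$, (4.6) and (4.8) bound its integral by $C\varepsilon_1^2t_*^{-1/2+2\theta}$. Since $\frac14-3\theta>\frac15$, the claim follows.

Now let $s=G$ or $s=\mathcal DG$. Since $P\mathcal N=0$, Lemmas 3.3(ii) and 3.1(a) give
$$|\mathcal K_s\mathcal N|_2=|\mathcal K_{(1-m)s}\mathcal N|_2\lesssim\varepsilon_1^2\langle t\rangle^{-1/2+2\theta}.\tag{4.11}$$
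Lemma 3.2 gives $|\mathcal K_s\mathcal I|_2\lesssim\varepsilon_2$ for $t\le t_*$. Inserting both bounds in (3.3), we get
$$|T^\alpha\partial_y^iS^ju|_2\lesssim\varepsilon_2\qquad(|\alpha|\le6\ell,\ \ i,j\le1,\ \ t\le t_*).\tag{4.12}$$

### Step 5. Decay at the rate $t^{-1}$

Let $|\alpha|\le5\ell+1$. In each term of $T^\alpha Q$, one factor carries at most $3\ell$ derivatives and is bounded by (4.3). The other is bounded by (4.12). Therefore
$$|T^\alpha F|_2^*\lesssim\varepsilon_2\langle t\rangle^{-1}.$$
We have $(\partial_t^2+\Lambda^2)u=\operatorname{Op}(B)F$, and $B$ is regular. So Lemma 3.1(c) gives
$$|T^\alpha\partial_y^i(\partial_t^2+\Lambda^2)u|_2\lesssim\varepsilon_2\langle t\rangle^{-1}\qquad(|\alpha|\le4\ell+1,\ i\le1).$$

Apply Lemma 3.4, at each fixed $y$, to $a=T^\alpha\partial_y^iu$ with $|\alpha|\le3\ell+1$ and $i\le1$. With (4.12), it gives $|\chi_0(|\nabla_x|)a|_\infty\lesssim\varepsilon_2t^{-1}$. The low-frequency part of $a$ is given by a regular symbol, so it decays faster by Lemma 3.1(b).

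Higher $y$-derivatives are recovered from $u_{yy}=u_{tt}+2u_y-\Delta_xu-F_1$, where $F_1$ is the interior component of $F$, together with (4.7). Thus
$$|\Gamma^\alpha u|_\infty\lesssim\varepsilon_2\langle t\rangle^{-1}\qquad(|\alpha|\le3\ell+1).$$

For $t\ge1$, (4.2) says that $U=(\nabla u,-u_t/2)$ up to quadratic terms, which (4.6) controls. The last estimate and (4.12) therefore bound the left side of (4.3) by $C(\varepsilon+\varepsilon_1^2)$.

Choose $\varepsilon_1=C_1\varepsilon$ with $C_1$ large, and then choose $\varepsilon_0$ small. Then (4.3) holds on $[0,4]$, and on any interval $[0,t_*]$ where it holds it improves to $\varepsilon_1/2$. By continuity and Proposition 2.5, the solution is global and (4.3) holds for all $t$.

Together with (4.4), this proves part (a). The Taylor coefficient is $|\tilde\nabla h|=2|e_3-\tilde\nabla\zeta|\ge1$.

### Step 6. Asymptotics

For $t\ge1$, (2.1) and (4.2) show that $\tilde\nabla\cdot v=u_{tt}+2u_y$ up to terms of size $O(\varepsilon^2t^{-2})$. The function $u_{tt}+2u_y$ is obtained from $F$ through the symbol
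$$(\lambda^2+2+2\partial_y)G=(\lambda^2+2+2\partial_y)G_0+2e^{\mu(y+y')},$$
which is regular. Lemma 3.1(b) proves part (b).

For part (c), (4.2) gives $\eta=-\frac12u_t|_{y=0}+O_{L^2}(\varepsilon^2t^{-1+\theta})$. Fix $t_*$, and decompose $\mathcal M\partial_tF=\mathcal N+\mathcal I$ as in Step 4. Then $u_t=\mathcal K_G\mathcal N+\mathcal K_G\mathcal I$, and (4.11) bounds the first term.

Insert (3.5) in the second term. Splitting the time integral at $t/2$ and using (4.10), we see that the error in (3.5) contributes $O(\varepsilon\langle t\rangle^{-1/5})$. Extending the main terms of the integral from $t'\le t$ to $t'\le t_*$ costs the same amount. Hence there are $\eta_\pm^{t_*}$, of size $O(\varepsilon)$ in $L^2$ and with Fourier support in $\{|k|\ge1\}$, such that
$$\Big\|\eta(t)-\sum_\pm e^{\pm it\Lambda}\eta_\pm^{t_*}\Big\|_{L^2}\lesssim\varepsilon\langle t\rangle^{-1/5}\qquad(0\le t\le t_*).$$
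Take weak limits $\eta_\pm$ along a sequence $t_*\to\infty$. Taking real parts gives (c), with $\eta_\infty=\eta_++\overline{\eta_-}$. ∎

## 5. Proof of Theorem 2

Let $\varepsilon=\|U_0\|_{H^{N_\delta}}$, so that $\sigma\lesssim\varepsilon$. If $\sigma=0$, Theorem 1 applies, so assume $\sigma>0$. Fix an integer $n\ge\max(N_0,16/\delta)$.

**Irrotational comparison data.** Define $\phi$ from $U_0$ as in Step 1. By (4.1),
$$\|\tilde\nabla\phi-v_0\|_{L^2}\lesssim\sigma,\qquad\|\tilde\nabla\phi-v_0\|_{H^{N_\delta-1}}\lesssim\varepsilon.$$
Let $n'$ be given by Lemma 2.4(ii) with $n+1$ in place of $n$. If $N_\delta$ is large enough, interpolation gives
$$\|\tilde\nabla\phi-v_0\|_{C^{2n'}}\lesssim\varepsilon(\sigma/\varepsilon)^{1-\delta/4}.$$
The defects of $U_0$ vanish. So the first $n'$ defects of $(\tilde\nabla\phi,\zeta_0)$ satisfy the same bound in $C^{n'}$. Lemma 2.4 then gives admissible irrotational data $U_0^\circ$, supported in $H_{R+2}$, with
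$$\|U_0-U_0^\circ\|_{H^{n+1}}\lesssim\varepsilon(\sigma/\varepsilon)^{1-\delta/4}\lesssim\varepsilon.$$
By Theorem 1 and (4.3), the corresponding solution $U^\circ$ is global, and $A^\circ(t)\lesssim\varepsilon\langle t\rangle^{-1}$.

**Stability.** Put $b(t)=\sum_{|\alpha|\le2}\|Z^\alpha(U-U^\circ)\|_{L^\infty}$, so that $A\le A^\circ+b$. Work on an interval contained in $[0,\sigma^{-1+\delta}]$ on which $b\le a_0/4$ and $\int_0^tb\le1$. For small $\varepsilon$, Proposition 2.3 gives
$$\|U-U^\circ\|\lesssim\varepsilon(\sigma/\varepsilon)^{1-\delta/4}\langle t\rangle^{\delta/2},\qquad X_n+X_n^\circ\lesssim\varepsilon\langle t\rangle^{\delta/2}.$$
Since $4/n\le\delta/4$, Sobolev's inequality and $L^2$ interpolation give
$$b(t)\lesssim\|U-U^\circ\|^{1-4/n}(X_n+X_n^\circ)^{4/n}\lesssim\varepsilon^{\delta/2}\sigma^{1-\delta/2}\langle t\rangle^{\delta/2}.$$
For $t\le\sigma^{-1+\delta}$ it follows that
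$$b(t)+\int_0^tb\lesssim\varepsilon^{\delta/2}\sigma^{1-\delta/2-(1-\delta)(1+\delta/2)}=\varepsilon^{\delta/2}\sigma^{\delta^2/2}.$$
This improves both assumptions on $b$ when $\varepsilon_\delta$ is small. By continuity and Proposition 2.5, the solution exists on $[0,\sigma^{-1+\delta}]$. ∎
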